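\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}{Property}
\newtheorem{question}{Question}
\def\form#1#2{\left\langle#1 | #2 \right\rangle}
\def\allone{\vec{\mathbf{1}}}
\def\dd{\mathbf{d}} \def\ee{\mathbf{e}} \def\pp{\mathbf{p}}
\def\uu{\mathbf{u}} \def\vv{\mathbf{v}} \def\yy{\mathbf{y}}
\def\zz{\mathbf{z}} \def\DD{\mathbf{D}} \def\EE{\mathbf{E}}
\def\QQ{\mathbf{Q}} \def\F{\mathbb{F}} \def\Ex{\mathbb{E}}
\def\calP{\mathcal{P}} \def\calR{\mathcal{R}}
\def\calW{\mathcal{W}} \def\calZ{\mathcal{Z}}
\def\UEOPL{\textup{\textbf{UEOPL}}} \def\PPAD{\textup{\textbf{PPAD}}}
\def\lcp{\mathrm{lcp}} \def\step{\mathrm{step}} \def\nxt{\mathrm{next}}
\def\out{\mathrm{out}} \def\fr{\mathrm{fr}} \def\tail{\mathrm{tail}}
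\def\tab{\mathrm{tab}} \def\mdl{\mathrm{mid}}
\def\Suc{\mathrm{Suc}} \def\Pre{\mathrm{Pre}} \def\Pot{\mathrm{Pot}}

\begin{document}

\title{On the Constant-Factor Inapproximability of\\ Leontief Market Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every constant $\alpha$, finding prices in a Leontief exchange economy at which the demand for each good is at most $\alpha$ times its supply is \UEOPL-hard under quasi-polynomial-time reductions. Thus Arrow-Debreu equilibria cannot be approximated in polynomial time within any constant factor, unless every problem in \UEOPL\ has a quasi-polynomial-time algorithm. The same conclusion follows from the sub-exponential hardness of Learning With Errors. Earlier hardness results for exchange economies allowed only an error smaller than a fixed fraction of the supply. Under either assumption, the approximation scheme conjectured by Huang and Teng does not exist, and no fixed $\epsilon<1$ is attainable in polynomial time. The hardness persists when all entries of the economy are perturbed by arbitrarily large constant factors. If \UEOPL\ requires sub-exponential time, it extends to a factor that grows with the number of goods.
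\end{abstract}

\section{Introduction}

In a {\em Leontief economy}, $n$ traders exchange $m$ divisible goods, each available in one unit. Two non-negative $m\times n$ matrices describe the economy.
\begin{itemize}
\item Column $\ee_j$ of the {\em endowment matrix} $\EE$ is the bundle owned by trader $j$. The rows of $\EE$ sum to 1.
\item Column $\dd_j\neq 0$ of the {\em demand matrix} $\DD$ is the bundle that trader $j$ needs for each unit of utility.
\end{itemize}
At prices $\pp$, trader $j$ has the {\em budget} $\form{\ee_j}{\pp}$ and pays the {\em cost} $\form{\dd_j}{\pp}$ per unit of utility. Her best affordable utility is the ratio of the two. For $\alpha\geq 1$, we call non-negative vectors $(\uu,\pp)$ with $\pp\neq0$ an {\em $\alpha$-equilibrium} if
\begin{equation}\label{eqn:def}
\form{\ee_j}{\pp}\leq u_j\form{\dd_j}{\pp}\ \mbox{ for all $j$},\qquad\mbox{and}\qquad \DD\uu\leq\alpha\allone .
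\end{equation}
That is, $\alpha$ times the supply suffices to satisfy everybody. Equivalently, the actual supply can give each trader a $1/\alpha$ fraction of her best affordable utility. The case $\alpha=1$ is the equilibrium condition of Arrow and Debreu \cite{AD}.

Codenotti, Saberi, Varadarajan, and Ye \cite{CSVY} encoded two-person games as Leontief economies. Building on their reduction, Huang and Teng \cite{HT} proved that the problem is \PPAD-hard when $\alpha-1$ is inverse polynomial. They conjectured that every constant error can be achieved in polynomial time. Behind their conjecture lies a more basic question.

\begin{question}[Constant-Factor Leontief?]\label{que:const}
Is there any constant $\alpha$, however large, for which an $\alpha$-equilibrium can be found in polynomial time?
\end{question}

Later work has settled much about small errors. Exact Leontief equilibria are \textbf{FIXP}-hard \cite{GMVY}. Chen, Paparas, and Yannakakis \cite{CPY} proved \PPAD-hardness for non-monotone markets, and Rubinstein \cite{Rub18} obtained a version with a small constant error. For separable piecewise-linear concave utilities, Deligkas, Fearnley, Hollender, and Melissourgos \cite{DFHM24,DFHM26} proved \PPAD-hardness for clearing errors below $1/11$ and then $1/9$. Goldberg, Hollender, and Tyrovolas \cite{GHT} raised this to $1/3$. The last two results also tolerate a small constant loss of utility, given the PCP theorem for \PPAD\ announced in \cite{OAI}.

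These results leave open even the case $\alpha=2$, and the experience with Fisher markets, where budgets are fixed, suggests a positive answer. There, Leontief utilities are handled by a convex program \cite{Eis}. Moreover, Garg, Tao, and V\'egh \cite{GTV} give every buyer half of her optimal utility in polynomial time, for a class that includes the hard markets of \cite{DFHM24,DFHM26,GHT}.

In this paper, we show that the answer to Question \ref{que:const} is very likely negative. For every constant $\alpha$, finding an $\alpha$-equilibrium is \UEOPL-hard under quasi-polynomial-time reductions (Theorem \ref{thm:main}). The class \UEOPL\ \cite{FGMS} is a subclass of \PPAD\ that contains the P-matrix linear complementarity problem. Our reduction also applies to the instances on which the cryptographic hardness of \PPAD\ rests \cite{BPR,CHK,JKKZ}. Our assumption is stronger than $\PPAD\not\subseteq\textbf{P}$, and in return it excludes all constant factors. We also obtain a lower bound for the factor $(\log\log\log m)^{1/7}$ (Theorem \ref{thm:grow}).

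Huang and Teng further asked whether noise makes the problem easy. Their noise is additive. Since economic data are usually known up to a relative error, we consider the following version.

\begin{question}[Leontief under Large Relative Noise?]
Can an equilibrium be found in smoothed polynomial time if every entry of $\EE$ and $\DD$ is perturbed by a sufficiently large constant factor?
\end{question}

Theorem \ref{thm:smooth} gives a negative answer here too.

The following example shows why a constant factor can carry information. Number the goods and traders $1,\dots,m$. Trader $t$ owns good $t$ and, for $t<m$, needs one unit of every later good. With $P_t=\sum_{i\geq t}p_i$, condition (\ref{eqn:def}) gives $u_t\geq (P_t-P_{t+1})/P_{t+1}\geq\ln(P_t/P_{t+1})$. Hence the last good carries at least an $e^{-\alpha}$ fraction of the total price. We reproduce this effect on a line of exponential length. Each trader then holds only a few symbols of encoded positions on the line. The main difficulty is that an $\alpha$-equilibrium may mix in arbitrary false information, which can outweigh the true information and can scatter money over so many positions that none is recognizable. We overcome this with a rule for advancing along the line whose outputs concentrate on few positions, whatever the distribution of its inputs.

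Several of our tools come from elsewhere. Storing checkpoints along a verifiable line goes back to Bennett \cite{Ben} and to \cite{AKV,BPR}. Locally updatable encodings of a line were used by Rubinstein \cite{Rub16}. Our rule for advancing is in the spirit of the common-prefix recursion used in differential privacy to find interior points \cite{BNS,BNSV}. We decode along lines and curves as in \cite{AS,STV}.

\section{Notations}

Bold letters denote matrices, vectors and lists, and $[k]=\{1,\dots,k\}$. Logarithms are in base 2, and $(a)_+=\max(a,0)$. Quasi-polynomial time means time $\exp((\log N)^{O(1)})$ on inputs of length $N$. We also use the following notations.
\begin{itemize}
\item $\F$: the field with a prime number $q$ of elements. Each line $\Lambda$ in $\F^\ell$ has a fixed affine parametrization $t\mapsto\Lambda(t)$, and $P|_\Lambda=P\circ\Lambda$. Distinct polynomials of total degree at most $k$ agree on at most a $k/q$ fraction of the points.
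\item $\hat z$: the multilinear polynomial on $\F^\ell$ whose values on $\{0,1\}^\ell$, in lexicographic order, form the string $z\in\{0,1\}^{2^\ell}$.
\item $\bot$: a blank entry. Tuples are evaluated and restricted entry by entry, and blanks stay blank.
\item $\lcp(r,r')$: the length of the longest common prefix of two strings. Integers are written with the most significant bit first, and $r|k$ is $r$ with all bits after the $k^{th}$ set to 0.
\item The {\em load} of good $i$: the quantity $(\DD\uu)_i$.
\end{itemize}

\section{Unique Lines and Their Certificates}

\begin{definition}[Unique Line]
An instance of \textup{LINE} consists of a string $y_0\in\{0,1\}^\nu$ and circuits computing $V(t,y)\in\{0,1\}$ and $S(t,y)\in\{0,1\}^\nu$, for $0\leq t<2^\nu$ and $y\in\{0,1\}^\nu$. We require $V(0,y_0)=1$ and take $V(2^\nu-1,\cdot)$ to be $0$. A solution is either
\begin{itemize}
\item an {\em end}: $(t,y)$ with $V(t,y)=1$ and $V(t+1,S(t,y))=0$, or
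\item a {\em collision}: $(t,y,y')$ with $y\neq y'$ and $V(t,y)=V(t,y')=1$.
\end{itemize}
\end{definition}

LINE is \UEOPL-hard. The defining problem of \UEOPL\ \cite{FGMS} has circuits $\Suc,\Pre,\Pot$ with $\Pre(0)=0\neq\Suc(0)$ and $\Pot(0)=0$. Its solutions include
(i) any $y$ with $\Pre(\Suc(y))\neq y$;
(ii) any other $y\neq\Suc(y)$ with $\Pot(\Suc(y))\leq\Pot(y)$; and
(iii) any $y\neq y'$, neither fixed by $\Suc$, with $\Pot(y)\leq\Pot(y')<\Pot(\Suc(y))$.
Put $V(t,y)=1$ when $\Pre(\Suc(y))=y$ and $\Pot(y)\leq t<\Pot(\Suc(y))$. Put $S(t,y)=y$ when $t+1<\Pot(\Suc(y))$, and $S(t,y)=\Suc(y)$ otherwise. Then $V(0,0)=1$ unless $0$ is a solution. An end gives a solution $\Suc(y)$ of type (i) or (ii), and a collision gives one of type (iii).

LINE also captures the relaxed Sink-of-Verifiable-Line problem of \cite{CHK}. There a verifier accepts the true $t^{th}$ vertex at every time $t$, and one must find either an accepted vertex at the final time or a false vertex that is accepted. An end is such a vertex, and so is one of the two vertices of a collision. Jawale, Kalai, Khurana, and Zhang \cite{JKKZ} proved that this problem is sub-exponentially hard on average if Learning With Errors (LWE) is sub-exponentially hard.

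Fix an instance of LINE of length $N$. Take a circuit of fan-in two that computes $V(t,y)$, $S(t,y)$ and $t+1$. Let it have $M$ gates, including the inputs, where $M$ is a power of 2. Let $\tab(t,y)\in\{0,1\}^M$ list the values of the gates in topological order. A {\em rank} is an integer with $\Delta=\nu+\log M$ bits. Let $s=2^\ell$ be the least power of 2 that is at least $2M(\Delta+3)$, so that $\ell=O(\log N)$.

\subsection{A Stable Way to Advance}

For $0\leq e<f\leq\Delta$, written with $\ell$ bits, let $\mdl(e,f)=f|(\lcp(e,f)+1)$. This number lies in $(e,f]$ and depends only on the longest common prefix of $e$ and $f$.

We define a symmetric function $\step$ of three ranks $r_1\leq r_2\leq r_3$. If they are equal, its value is $r_1+1$. Otherwise $\lcp(r_1,r_2)$ and $\lcp(r_2,r_3)$ are two different numbers $e<f$. Let $J$ be the interval of ranks that share their first $\mdl(e,f)$ bits with $r_2$, and put
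\[
\step(r_1,r_2,r_3)=\begin{cases}\min J&\mbox{if }\lcp(r_1,r_2)=e,\\ 1+\max J&\mbox{if }\lcp(r_2,r_3)=e.\end{cases}
\]
In the first case $r_1\notin J$, and in the second $r_3\notin J$. So $\step$ always exceeds $r_1$, and it is at most $r_3$ unless the three ranks are equal.

\begin{lemma}[Stability]\label{lem:stable}
For every distribution $\psi$ on ranks and every $0<\xi<1$, there is a set $\calR$ with $|\calR|\leq3\ell/\xi^3$ such that the $\step$ of three independent samples from $\psi$ lies in $\calR$ with probability at least $1-6\xi$.
\end{lemma}
\begin{proof}
The mass of a prefix is the probability that a sample starts with it. For any distribution on strings of a fixed length, the longest common prefix of two independent samples has mass less than $\xi$ with probability at most $\xi$. Indeed, the second sample would have to start with the shortest prefix of the first that has mass less than $\xi$.

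There are at most $1/\xi$ maximal prefixes of $\psi$-mass at least $\xi$. Extend each to a rank $o_i$, and let $\psi_i$ be the distribution of the $\ell$-bit number $\lcp(o_i,r)$ for $r\sim\psi$. Except with probability $3\xi+3\xi^{-1}\xi^2=6\xi$, every pair $r,r'$ of our samples satisfies two conditions. Their longest common prefix is a prefix of some $o_i$. And for every $i$, the longest common prefix of $\lcp(o_i,r)$ and $\lcp(o_i,r')$ has $\psi_i$-mass at least $\xi^2$.

Assume these conditions. If the samples are equal, the value of $\step$ is some $o_i+1$. Otherwise choose $o_i$ that starts with the $f$ bits shared by the closest pair, which includes $r_2$. One member $r$ of this pair has $\lcp(o_i,r)=f$, and the third sample $r'$ has $\lcp(o_i,r')=e$. So, given $i$, there are at most $\ell/\xi^2$ possible values of $\mdl(e,f)$. This value and $o_i$ determine $J$. Altogether $\step$ has at most $\xi^{-1}(1+2\ell/\xi^2)$ possible values.
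\end{proof}

\subsection{Certificates}

For $0\leq i<M$, a {\em row of rank $tM+i$} is a string of length $2M$ consisting of $\tab(t,y)$, then the first $i$ bits of $\tab(t+1,S(t,y))$, and then zeros, where $V(t,y)=1$. Its {\em successor} is obtained by writing the next bit of the second half. If $i=M-1$, we then also move the second half into the first and clear the second. The successor is a row of the next rank unless $(t,y)$ is an end.

An {\em item} is a string $z$ of length $s$ that stores, in consecutive fields of length $2M$ padded with zeros, a rank $r$, an index $j\in[\Delta+1]$, and strings $Y_0,\dots,Y_\Delta$. We call $r$ the {\em claim} of $z$. Let $\bar r=r$ if $j=\Delta+1$. Otherwise we require the $j^{th}$ bit of $r$ to be 0, and let $\bar r=r|j+2^{\Delta-j}>r$. The item is {\em valid} if each $Y_k$ is a row of rank $\bar r|k$. A valid item certifies that the line reaches its claim.

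Let $z_0$ be the valid item with $r=\bar r=0$ built from $y_0$. We write $\hat r$ for the multilinear extension of $r$ padded with zeros to length $s$. A polynomial is {\em valid} if it equals $\hat z$ for a valid item $z$, and we then identify it with $z$.

For three valid items we define an item $\nxt(z_1,z_2,z_3)=(r^*,j^*,Y_0^*,\dots,Y_\Delta^*)$. Its claim $r^*$ is the $\step$ of their claims. Let $(r,j,Y_0,\dots,Y_\Delta)$ be the first of the three with the largest claim.
\begin{itemize}
\item If $r^*\leq\bar r$, let $j^*$ be the first position where $r^*$ and $\bar r$ differ, or $\Delta+1$ if there is none. Let $Y_k^*=Y_{\min(k,j^*)}$.
\item Otherwise $r^*=\bar r+1$. Let $j^*=\Delta+1$, and let $k_0$ be the position of the last 0 of $\bar r$. Let $Y^*_k=Y_k$ for $k<k_0$, and let $Y^*_k$ be the successor of $Y_\Delta$ for $k\geq k_0$.
\end{itemize}

\begin{lemma}[Local Access]\label{lem:items}
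Let $q>\ell$.
\begin{itemize}
\item[(a)] If $z_1,z_2,z_3$ are valid and $\nxt(z_1,z_2,z_3)$ is not, they reveal an end. Any $\Delta+2$ distinct valid items with the same claim reveal a collision.
\item[(b)] There are $\ell q^\ell+O(s)$ deterministic {\em tests}, each making $O(\ell)$ adaptive queries, such that a polynomial of degree at most $\ell$ on $\F^\ell$ is valid if and only if it passes all of them.
\item[(c)] Given $x\in\F^\ell$ and oracles for valid $\hat z_1,\hat z_2,\hat z_3$, one can compare their claims and compute $\hat z(x)$ and $\hat r(x)$, where $z=\nxt(z_1,z_2,z_3)$ has claim $r$. This takes polynomial time and $\ell^{O(1)}$ queries and random field elements, and errs with probability at most $\ell^{O(1)}/q$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) In the first case of the definition, the new item has $\overline{r^*}=\bar r|j^*$ and is valid. In the second case it is valid unless the successor of $Y_\Delta$ is not a row, which gives an end. Among $\Delta+2$ valid items with the same claim, two have the same index. They contain different rows of the same rank, which gives a collision.

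(b) For each $x$ and $i$, test that $P(x)=(1-x_i)P(x|_{x_i=0})+x_iP(x|_{x_i=1})$. These tests enforce multilinearity. Test that each value on $\{0,1\}^\ell$ is a bit, that each padding bit is 0, and that $j$ is admissible. Test each bit of each $Y_k$ against the bits that determine it, and test that the output gate for $V$ in its first half is 1. Such a test reads $j$, at most $1+\log M$ bits of $\bar r|k$, and at most three bits of $Y_k$.

(c) Call a string {\em accessible} if its multilinear extension can be evaluated anywhere with $\ell^{O(1)}$ queries. Known strings are accessible. So are the dyadic substrings of an accessible string, by fixing variables, and its periodic repetitions, by ignoring variables.

Clearing a string $z$ outside the dyadic interval with address $(c_1,\dots,c_k)$ gives the extension
\[
\hat z(c_1,\dots,c_k,x_{k+1},\dots,x_\ell)\prod_{i\leq k}\bigl(c_ix_i+(1-c_i)(1-x_i)\bigr).
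\]
Every interval is a disjoint union of at most $2\ell$ dyadic intervals. Hence overwriting a known interval of one accessible string with the same interval of another multiplies the number of queries by $O(\ell)$.

We can also find the first or last position where two accessible strings differ. Use binary search, and compare dyadic substrings by evaluating their extensions at a random point. Each comparison errs with probability at most $\ell/q$. This gives the order of ranks, their $\lcp$, and the last 0 in a prefix.

Finally, $\bar r$, $r^*$, $j^*$, the successor of $Y_\Delta$, and the new item are obtained by a constant number of these operations and by reading $O(\ell)$ bits. In particular, the new rows arise by overwriting one interval with the periodic repetition of a single row.
\end{proof}

\section{Leontief Market Equilibria: Constant Factors and Smoothed Complexity}

In this section we describe the reduction and derive the main theorems. The reduction is analyzed in the next section.

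\subsection{Approximate Market Equilibria}

Definition (\ref{eqn:def}) allows goods to remain unsold and does not bound spending. A hardness result for it therefore covers the stricter notions as well. In particular, an $\epsilon$-approximate equilibrium in the sense of \cite{HT} satisfies
\[
u_j\geq(1-\epsilon)\form{\ee_j}{\pp}/\form{\dd_j}{\pp}\qquad\mbox{and}\qquad\DD\uu\leq(1+\epsilon)\allone .
\]
Dividing $\uu$ by $1-\epsilon$ makes it a $\frac{1+\epsilon}{1-\epsilon}$-equilibrium. From now on $\alpha\geq2$ is an integer.

\subsection{Reduction from LINE to LEONTIEF}

The following parameters depend only on $\alpha$:
\begin{gather*}
T=10^8\alpha^6,\quad \theta=(8000\alpha^3)^{-T},\quad \varepsilon=\theta^2,\quad A=\frac{64\alpha^2}{\theta},\quad \beta=\Bigl(\frac{\theta}{128\alpha}\Bigr)^2,\\
L=\frac{16}{\beta^3},\quad K=3L^2,\quad B=\frac{4A^3L}{\beta},\quad \xi=\frac1{12B^3}.
\end{gather*}
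The remaining ones also depend on the size of the instance:
\begin{gather*}
\eta=\frac{\varepsilon\xi^3}{3\ell},\quad \phi=\frac{\beta\eta}{4L},\quad \eta'=\frac{\beta\phi}{8A^3L},\quad b=\frac{L^2}{\varepsilon\eta'},\\
Z=\frac{sL}{\eta'},\quad R=\frac{\alpha KZ}{\varepsilon},\quad \delta=\frac{\varepsilon^3}{4\alpha K^2R^K}.
\end{gather*}
Let $q$ be the least prime above $(s/\delta)^{c_0K}$, where $c_0$ is a sufficiently large absolute constant. For fixed $\alpha$, we have $b=O(\log N)$ and $q=N^{O(1)}$.

We divide the $K$ {\em slots} of a $K$-tuple into $L$ {\em blocks}, and each block into three lists of length $L$. Let $\tau$ be a $K$-tuple of polynomials on $\F^\ell$ and blanks. From each list select the first valid item with the largest claim, or $z_0$ if the list has no valid item. Applying $\nxt$ within each block gives a list $\out(\tau)$ of $L$ items. For a list $\zz$ of $L$ items, let $\langle\zz\rangle_x\in\F^L\times\F^L$ consist of the values $\hat z(x)$ of its items and the values $\hat r(x)$ of their claims.

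The economy has three layers, each divided into {\em submarkets}. A trader demands only goods of her own submarket, and all demands not specified below are 0.

We describe the endowments by {\em letters}. A letter to layer 1 is an element of $\F^L\times\F^L$, and a letter to layer 2 or 3 is an element of $(\F\cup\{\bot\})^K$. Each letter is posted at a point $x\in\F^\ell$ and has a set of {\em recipients}, who share equally whatever is assigned to it. Each good {\em sends} a possibly random letter, and half of the good is assigned to letters according to this distribution. The other half is divided equally among the $q^\ell$ {\em source letters} to layer 1, namely $\langle(z_0,\dots,z_0)\rangle_x$ at $x$.

\paragraph{Layer 1: sampling.}
Fix a family of at most $q^2$ hash functions $h:\F\to[b]$ in which any two distinct elements collide with probability at most $1/b$. There is a submarket for each pair $(x,h)$. Its traders are the pairs $(\sigma,\yy)\in[b]^L\times\F^L$, and $\sigma$ is called the {\em type}. The recipients of the letter $(\yy,\yy')$ at $x$ are the traders $(h(\yy'),\yy)$, one in each submarket $(x,h)$.

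The goods are the pairs $(\vv,f)$. Here $f:[b]^L\to\F^L$ is any function, and $\vv$ is any non-negative vector indexed by types, with $\|\vv\|_2\leq1$, whose entries are multiples of $1/(2b^L)$. Trader $(\sigma,f(\sigma))$ demands $v_\sigma$ units of this good.

The good {\em flags} $c\in[b]$ if $\sum_{\sigma\ni c}v_\sigma^2\geq\phi$, where $\sigma\ni c$ means that some entry of $\sigma$ is $c$. To draw a {\em sample}, pick $\sigma$ with probability $v_\sigma^2$ and take $f(\sigma)$, blanking its $k^{th}$ entry whenever $\sigma_k$ is not flagged. With the remaining probability the sample is all blank. The good sends to layer 2, at $x$, the concatenation of $3L$ independent samples.

\paragraph{Layer 2: decoding.}
There is a submarket for each line $\Lambda$. Its traders are the pairs $(t,\yy)$, where $t\in\F$ and $\yy$ is a letter. The recipients of $\yy$ at $x$ are all such traders with $\Lambda(t)=x$. The goods are the $K$-tuples $\QQ$ whose entries are blanks or univariate polynomials of degree at most $\ell$. Let $|\QQ|$ be the number of non-blank entries. Trader $(t,\yy)$ demands $R^{|\QQ|}$ units of $\QQ$ if $y_k=Q_k(t)$ whenever $Q_k\neq\bot$. The good sends $\QQ(t)$ at $\Lambda(t)$ to layer 3, for a uniformly random $t$.

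\paragraph{Layer 3: computing.}
By Lemma \ref{lem:items}(c), a randomized {\em program} computes $\langle\out(\tau)\rangle_x$ from oracles for $\tau$, provided it is told which slots are valid. We clock it so that it outputs some letter whatever answers it receives. A {\em refutation} $\rho$ assigns one test of Lemma \ref{lem:items}(b) to each of some non-blank slots, and $|\rho|$ is the number of these slots. The {\em run} for $\rho$ performs these tests and then executes the program, declaring the other non-blank slots valid. We pad all runs to the same number $\kappa=K\ell^{O(1)}$ of queries. Let $\F_*=\F\setminus[\kappa]$.

There is a submarket for each choice $\omega$ of a point $x_\omega$ and of the coins of the program. Its traders are the triples $(t,x,\yy)$, where $t\in\F_*$, $x\in\F^\ell$ and $\yy$ is a letter. The recipients of $\yy$ at $x$ are the traders $(t,x,\yy)$ for all $t$ and $\omega$.

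Let $\Gamma:\F\to\F^\ell$ be a curve of degree at most $\kappa$, let $\QQ$ be a $K$-tuple of blanks and univariate polynomials of degree at most $\kappa\ell$, and let $\rho$ be a refutation. Perform the run for $\rho$ with the point and coins of $\omega$, answering the $i^{th}$ query by $Q_k(i)$ if it is made to slot $k$. Then $(\Gamma,\QQ,\rho)$ is a good if the $i^{th}$ query point is $\Gamma(i)$ for every $i$, and every test in $\rho$ fails. For each $t\in\F_*$, trader $(t,\Gamma(t),\QQ(t))$ demands $R^{|\rho|}$ units of it. It sends the output of the run to layer 1, at $x_\omega$.

\medskip
Every trader demands some good; in layer 3, take constant polynomials and the empty refutation. Every non-zero demand is at least $1/(2b^L)\geq1/(2n)$.

The numbers $K$, $b/\ell$ and $(\log q)/\ell$ are at most $\theta^{-O(1)}$. A submarket of layer 1 has at most $((2b^L+1)q^L)^{b^L}$ goods, and all other sets above have size $\exp((\ell/\theta)^{O(1)})$. So the economy can be written down in time
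\begin{equation}\label{eqn:size}
\exp\bigl((\log N)^{C(\alpha)}\bigr),\qquad\mbox{where }\ \log C(\alpha)=O(\alpha^6\log\alpha).
\end{equation}

The next section is devoted to the following lemma.

\begin{lemma}[Approximation of Lines and Markets]\label{lem:main}
From the prices of any $\alpha$-equilibrium of this economy, a solution of the \textup{LINE} instance can be computed deterministically, in time polynomial in \textup{(\ref{eqn:size})} and in the length of the prices.
\end{lemma}

\begin{theorem}[Every Constant Factor is Likely Hard]\label{thm:main}
For every constant $\alpha$, finding an $\alpha$-equilibrium of a Leontief economy is \UEOPL-hard under quasi-polynomial-time reductions. So is finding an $\epsilon$-approximate equilibrium, for every constant $\epsilon<1$.

Therefore, neither problem has a polynomial or quasi-polynomial-time algorithm unless every problem in \UEOPL\ has a quasi-polynomial-time algorithm. Neither has one if LWE is sub-exponentially hard.
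\end{theorem}
\begin{proof}
Combine Lemma \ref{lem:main} and the bound (\ref{eqn:size}) with the two reductions to LINE in Section 3.
\end{proof}

\begin{theorem}[A Growing Factor]\label{thm:grow}
If a $(\log\log\log m)^{1/7}$-equilibrium can be found in quasi-polynomial time for all large $m$, then every problem in \UEOPL\ can be solved in time $\exp(N^{o(1)})$.
\end{theorem}
\begin{proof}
Take $\alpha=\lceil(\log\log N)^{1/7}\rceil$. Then $\log C(\alpha)=o(\log\log N)$. Hence (\ref{eqn:size}) is $\exp(N^{o(1)})$, and $\log\log\log m\leq\alpha^7$ for large $N$. Apply Lemma \ref{lem:main}.
\end{proof}

\subsection{The Smoothed Complexity under Relative Perturbations}

Let $(\bar\EE,\bar\DD)$ be an economy whose non-zero demands are at least $1/(2n)$, and let $c\geq1$. Define a strictly positive economy by
\[
e^\circ_{i,j}=\frac{\bar e_{i,j}}2+\frac1{2n},\qquad d^\circ_{i,j}=\bar d_{i,j}+\frac1{8\alpha c^3n^2}.
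\]

\begin{lemma}[Perturbed Markets]\label{lem:pert}
Suppose every entry of an economy $(\EE,\DD)$ is within a factor $c$ of the corresponding entry of $(\EE^\circ,\DD^\circ)$. If $(\uu,\pp)$ is an $\alpha$-equilibrium of $(\EE,\DD)$, then $(4c^2\uu,\pp)$ is a $4c^3\alpha$-equilibrium of $(\bar\EE,\bar\DD)$.
\end{lemma}
\begin{proof}
Let $\|\pp\|_1=1$. Then $\form{\ee_j}{\pp}\geq1/(2cn)$. Also $u_j\leq2\alpha cn$, since some $d_{i,j}$ is at least $1/(2cn)$. Therefore
\[
\form{\ee_j}{\pp}\leq cu_j\form{\bar\dd_j}{\pp}+\frac1{4cn}\leq cu_j\form{\bar\dd_j}{\pp}+\frac12\form{\ee_j}{\pp}.
\]
So $\form{\bar\ee_j}{\pp}\leq2c\form{\ee_j}{\pp}\leq4c^2u_j\form{\bar\dd_j}{\pp}$. Finally, $\bar\DD\leq c\DD$.
\end{proof}

Taking $c=1$ shows that Theorem \ref{thm:main} holds for economies with strictly positive entries, which always have exact equilibria \cite{AD}. A {\em relative perturbation} of magnitude $c$ multiplies each entry by a random factor in $[1/c,c]$, drawn from any efficiently samplable distribution, and then normalizes the rows of $\EE$.

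\begin{theorem}[Hardness under Large Relative Noise]\label{thm:smooth}
Fix any constants $\alpha$ and $c$. No algorithm for finding an $\alpha$-equilibrium has polynomial smoothed complexity under relative perturbations of magnitude $c$, unless every problem in \UEOPL\ can be solved in expected quasi-polynomial time.
\end{theorem}
\begin{proof}
After normalization, each entry has changed by a factor of at most $c^2$. Build $(\bar\EE,\bar\DD)$ by our reduction for the factor $\lceil4c^6\alpha\rceil$, and form $(\EE^\circ,\DD^\circ)$ with $c^2$ in place of $c$. Perturb it, run the algorithm, and apply Lemmas \ref{lem:pert} and \ref{lem:main}.
\end{proof}

\section{The Approximation Analysis}

In this section we prove Lemma \ref{lem:main}. Let $(\uu,\pp)$ be an $\alpha$-equilibrium with $\|\pp\|_1=1$. The {\em income} $I_i(x,\cdot)$ of a letter to layer $i$ at $x$ is $q^\ell$ times the value of the goods assigned to it.

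From now on, we multiply the prices and budgets in each layer by the number of its submarkets. This preserves the inequality between each trader's budget and cost. The {\em price of a submarket} is the sum of the prices of its goods, and its average over a layer is at most 1. Counting recipients gives the following facts.
\begin{itemize}
\item In layer 1, each recipient of a letter has budget at least its income $I_1$. In layer 2 the budget is $I_2/q$, and in layer 3 it is $I_3/(q^\ell|\F_*|)$.
\item $I_2(x,\yy)$ is half the average, over $h$, of $\sum_g p_g\Pr[g\mbox{ sends }\yy]$, summed over the goods $g$ of $(x,h)$.
\item $I_3(x,\yy)$ is half the average, over the lines $\Lambda\ni x$, of the total price of the goods of $\Lambda$ whose value at $x$ is $\yy$.
\item $I_1$ of a letter at $x$ is half the average, over $\omega$ with $x_\omega=x$, of the total price of the goods sending it. A source letter gets an additional $1/2$.
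\end{itemize}
We call a quantity {\em negligible} if it is at most $(s/\delta)^{O(K)}q^{-1/4}$, with an absolute implied constant. By the choice of $c_0$, each negligible term below is at most $\varepsilon/10$.

Let $w(x,\yy)\leq I_2(x,\yy)$ be the part of the income that comes from submarkets of price at most 8. Thus $\sum_\yy w(x,\yy)\leq4$. Call $c\in\F$ {\em popular} at $x$ if $\sum_{\yy\ni c}w(x,\yy)\geq\delta$. At most $H=4K/\delta$ elements are popular at each point.

We use two published results.

\begin{theorem}[Harsha-Kumar-Saptharishi-Sudan \cite{HKSS}]\label{thm:ldt}
There is an absolute constant $c_1>0$ such that the following holds whenever $\epsilon_0>(d/q)^{c_1}$. Let $f:\F^\ell\to\F$, and for each line let $Q_\Lambda$ be a polynomial of degree at most $d$. If $\Pr_{\Lambda,t}[Q_\Lambda(t)=f(\Lambda(t))]\geq2\epsilon_0$, then some polynomial of degree at most $d$ agrees with $f$ on at least an $\epsilon_0$ fraction of $\F^\ell$.
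\end{theorem}

\begin{theorem}[Pellikaan-Wu \cite{PW}]\label{thm:pw}
Given $f:\F^\ell\to\F$ and $d<q$, all polynomials of degree at most $d$ that agree with $f$ on at least a $2\sqrt{d/q}$ fraction of $\F^\ell$ can be listed in time polynomial in $q^\ell$.
\end{theorem}

\begin{lemma}[The Pool]\label{lem:pool}
In time polynomial in $q^\ell$, one can compute from $w$ a set $\calP$ of fewer than $\delta^{-4}$ polynomials of degree at most $\ell$ with the following property. For every choice of polynomials $Q_\Lambda$ of degree at most $\ell$,
\[
\Pr_{\Lambda,t}\bigl[\,Q_\Lambda(t)\mbox{ is popular at }\Lambda(t)\ \mbox{ and }\ Q_\Lambda\notin\calP|_\Lambda\,\bigr]\leq\delta .
\]
\end{lemma}
\begin{proof}
Choose functions $f_1,\dots,f_H$ whose values at each $x$ include the popular elements. Put $\epsilon_0=\delta/(4H)$. Let $\calP$ consist of the polynomials that agree with some $f_i$ on at least an $\epsilon_0/2$ fraction of the points. Theorem \ref{thm:pw} lists them. Since $\ell/q$ is much smaller than $\epsilon_0^2$, inclusion-exclusion shows that each $f_i$ contributes at most $4/\epsilon_0$ of them. So $|\calP|\leq256K^2/\delta^3<\delta^{-4}$.

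Fix $i$, and let $X$ be the set of points where $f_i$ agrees with a member of $\calP$. Let $f'(x)=x_1^{\ell+1}$ on $X$, and $f'=f_i$ elsewhere. A polynomial of degree at most $\ell$ agrees with $f'$ on a fraction of at most $\epsilon_0/2+(\ell+1)/q<\epsilon_0$. By Theorem \ref{thm:ldt}, the event that $Q_\Lambda(t)=f_i(\Lambda(t))$ and $\Lambda(t)\notin X$ has probability less than $2\epsilon_0$. If $Q_\Lambda\notin\calP|_\Lambda$, then $Q_\Lambda$ agrees with $f_i$ on at most $|\calP|\ell$ points of $X\cap\Lambda$. Summing over $i$ gives $H(2\epsilon_0+|\calP|\ell/q)\leq\delta$.
\end{proof}

\begin{quotation}
\noindent{\bf Algorithm} {\tt LineFromPrices}$(\pp)$
\begin{itemize}
\item[1.] Compute $w$ and $\calP$.
\item[2.] Let $\calZ$ consist of $z_0$ and of $\nxt(z_1,z_2,z_3)$ for all valid $z_1,z_2,z_3\in\calP\cup\{z_0\}$.
\item[3.] If $\calZ$ contains an invalid item, or $\Delta+2$ valid items with the same claim, return the solution given by Lemma \ref{lem:items}(a).
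\end{itemize}
\end{quotation}

The running time is as required. {\em For the rest of this section, assume that Step 3 finds nothing.} We will derive a contradiction.

Call $x$ {\em generic} if distinct polynomials among the members of $\calP$, the items of $\calZ$, and the extensions of their claims take distinct values at $x$. The fraction of non-generic points is negligible. Call a line {\em regular} if its submarket has price at most $1/\varepsilon$ and it contains a generic point.

Let $\tau$ range over $(\calP\cup\{\bot\})^K$, a set of size at most $\delta^{-4K}$. Let $p_\Lambda(\tau)$ be the price of the good $\tau|_\Lambda$ if $\Lambda$ is regular, and 0 otherwise. For $\zz\in\calZ^L$, define
\begin{equation}\label{eqn:mu}
\lambda(\tau)=\Ex_\Lambda\, p_\Lambda(\tau),\qquad
\mu(\zz)=\frac12\,\mathbf{1}[\zz=(z_0,\dots,z_0)]+\frac1{16\alpha}\sum_{\tau:\,\out(\tau)=\zz}\lambda(\tau).
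\end{equation}
Different tuples give different goods on a regular line. Hence $\lambda$ and $\mu$ have total mass at most 1. We now prove three properties, one for each layer.

\begin{property}[Computing]\label{pro:comp}
$\displaystyle \Ex_x\sum_{\zz}\bigl(\mu(\zz)-I_1(x,\langle\zz\rangle_x)\bigr)_+\leq\varepsilon$.
\end{property}
\begin{proof}
Call $\tau$ {\em large} if $\lambda(\tau)\geq q^{-1/4}$. The other tuples have negligible total mass. Fix a large $\tau$, and let $G(x)=\Ex_{\Lambda\ni x}\,p_\Lambda(\tau)-\lambda(\tau)$, a function of mean 0. Two distinct random points of a random line form a uniform pair of distinct points, so $\Ex_\Lambda(\Ex_{x\in\Lambda}G)^2\leq\Ex G^2/q$. Therefore
\[
\Ex G^2=\Ex_\Lambda\bigl[p_\Lambda(\tau)\,\Ex_{x\in\Lambda}G\bigr]\leq\varepsilon^{-1}\sqrt{\Ex G^2/q},
\]
that is, $\Ex G^2\leq1/(\varepsilon^2q)$. By Chebyshev's inequality, $I_3(x,\tau(x))\geq\lambda(\tau)/4$ on a set $X$ of generic points of density at least $3/4$.

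Fix a submarket $\omega$, of price $P_\omega$. For the trader $(t,x,\tau(x))$, let $U(t,x)$ be $|\F_*|$ times her utility and $C(t,x)$ be $q^\ell$ times her cost. Then $I_3(x,\tau(x))\leq U(t,x)C(t,x)$.

Let $\iota$ be the number of non-blank invalid slots of $\tau$. Choose a refutation $\rho$ with a failing test for each of them, and perform its run with the true oracles $\tau$. For every curve $\Gamma$ through the query points, $(\Gamma,\tau\circ\Gamma,\rho)$ is a good. For a random such curve and any $t\in\F_*$, the point $\Gamma(t)$ is uniform. Averaging the loads of these goods gives $\Ex_{t,x}U\leq\alpha R^{-\iota}$.

For a good $g=(\Gamma,\QQ,\rho_g)$, let $\pi_g(\tau)$ be the fraction of $t\in\F_*$ for which $\Gamma(t)$ is generic and $\QQ(t)=\tau(\Gamma(t))$. Genericity gives $\sum_\tau\pi_g(\tau)\leq1$. By the Cauchy-Schwarz inequality,
\[
\frac{\lambda(\tau)}8\leq\Bigl(\Ex_{t,x}\mathbf{1}_X\sqrt{UC}\Bigr)^2\leq\alpha R^{-\iota}\,\Ex_{t,x}[\mathbf{1}_XC]\leq\alpha\sum_gp_gR^{|\rho_g|-\iota}\pi_g(\tau).
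\]
If $\QQ\neq\tau\circ\Gamma$, then $\pi_g(\tau)\leq\kappa\ell/|\F_*|$. If $\QQ=\tau\circ\Gamma$, the run of $g$ receives true answers, so it refutes only invalid slots and $|\rho_g|\leq\iota$. Call $g$ {\em correct for $\tau$} if $\QQ=\tau\circ\Gamma$ and $|\rho_g|=\iota$. Summing the contributions of the other goods over $\tau$, we obtain
\[
\sum_{\tau\ \mathrm{large}}\Bigl(\frac{\lambda(\tau)}{8\alpha}-\sum_{g\ \mathrm{correct\ for}\ \tau}p_g\pi_g(\tau)\Bigr)_+\leq P_\omega\Bigl(\frac1R+\frac{\delta^{-4K}R^K\kappa\ell}{|\F_*|}\Bigr)\leq\frac{\varepsilon P_\omega}{2}.
\]
A correct good tells the program exactly which slots of $\tau$ are valid. So, for each $\tau$, all correct goods send $\langle\out(\tau)\rangle_{x_\omega}$, except for a negligible fraction of the $\omega$. The property follows by averaging over $\omega$, using the formula for $I_1$ and $\sum_\tau\pi_g(\tau)\leq1$.
\end{proof}

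The {\em frequency} $\fr(r)$ of a rank is the $\mu$-mass of the lists that contain an item with claim $r$. Thus $\fr(0)\geq1/2$ and $\sum_r\fr(r)\leq L$. Let $\calZ'$ be the set of items of $\calZ$ whose claim has frequency at least $\eta'$. Since Step 3 found nothing,
\begin{equation}\label{eqn:few}
|\calZ'|\leq(\Delta+1)L/\eta'\leq Z .
\end{equation}
Let $\calW\subseteq(\calZ'\cup\{\bot\})^{3L}$. A tuple $\tau$ {\em wins} for $\calW$ if one of its blocks belongs to $\calW$. A letter $\yy$ at $x$ {\em wins} if one of its blocks equals $\zeta(x)$ for some $\zeta\in\calW$. Let $\lambda(\calW)$ be the $\lambda$-mass of the winning tuples, and let $w(\calW)=\Ex_x\sum_{\yy\ \mathrm{wins}}w(x,\yy)$.

\begin{property}[Decoding]\label{pro:dec}
For every such $\calW$, we have $\alpha\lambda(\calW)\geq w(\calW)-11\varepsilon$.
\end{property}
\begin{proof}
For a trader $j=(t,\yy)$ of a line $\Lambda$, put $w_j=w(\Lambda(t),\yy)$ and $U_j=qu_j$. Then
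\begin{equation}\label{eqn:two}
w_j\leq\sum_gU_jd_{g,j}p_g,\qquad\mbox{and}\qquad\Ex_t\sum_\yy U_jd_{g,j}\leq\alpha\ \mbox{ for every good $g$}.
\end{equation}
The all-blank good gives $\Ex_t\sum_\yy U_j\leq\alpha$. Below, a {\em total} means $\Ex_\Lambda\Ex_t\sum_\yy$.

Keep only the traders whose letter wins, whose point $\Lambda(t)$ is generic, and whose line has price at most $1/\varepsilon$. Their lines are regular, and their total of $w_j$ is at least $w(\calW)-8\varepsilon$. For each of them fix a winning block and the corresponding $\zeta\in\calW$. Call a term $U_jd_{g,j}p_g$, with $g=\QQ$ and $d_{g,j}>0$, {\em bad} if there is a slot $k$ such that
\begin{itemize}
\item[(i)] $k$ is in the fixed block, $\zeta_k\neq\bot$, and $Q_k=\bot$; or
\item[(ii)] $Q_k\neq\bot$, and $Q_k(t)$ is not popular at $\Lambda(t)$; or
\item[(iii)] $Q_k\neq\bot$, $Q_k(t)$ is popular at $\Lambda(t)$, and $Q_k\notin\calP|_\Lambda$.
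\end{itemize}
If a term is not bad, then $\QQ=\tau|_\Lambda$ for some $\tau$. On the fixed block, $\tau$ and $\zeta$ have the same blanks and the same values at a generic point, so they are equal and $\tau$ wins. By (\ref{eqn:two}), these terms total at most $\alpha\lambda(\calW)$.

The first inequality of (\ref{eqn:two}) remains true if we divide its terms into groups and cap the sum of each group at $w_j$. So it suffices to show that each kind of bad terms, suitably capped, totals at most $\varepsilon$.

(i) Replacing $Q_k=\bot$ by the restriction of $\zeta_k\in\calZ'$ gives a good that the trader demands $R$ times as much. For each $g$ there are at most $KZ$ such goods, by (\ref{eqn:few}), and each has load at most $\alpha$. So these terms total at most $\alpha KZ/R=\varepsilon$.

(ii) Fix $k$. For a line, a parameter $t$ and an unpopular $c$, let $U(c)$ be the sum of $U_j$ over the traders $(t,\yy)$ with $y_k=c$. Let $\Pi(c)$ be the total price of the goods with $Q_k(t)=c$. The capped terms of these traders sum to at most
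\[
\min\bigl(\delta,R^KU(c)\Pi(c)\bigr)\leq\sqrt{\delta R^KU(c)\Pi(c)} .
\]
By the Cauchy-Schwarz inequality, the total over all $k$ is at most $K\sqrt{\delta R^K\alpha}\leq\varepsilon$.

(iii) For a regular line and a parameter $t$, let $U=\sum_\yy U_j$, and let $\Pi$ be the total price of the goods satisfying (iii) for some $k$. Put $\Pi=0$ on the other lines. Pick a good on each regular line, choosing $g$ with probability at least $\varepsilon p_g$. Applying Lemma \ref{lem:pool} to each slot and averaging gives $\Ex_{\Lambda,t}\Pi\leq K\delta/\varepsilon$. The capped terms at $(\Lambda,t)$ sum to at most $\min(4,R^KU\Pi)\leq\sqrt{4R^KU\Pi}$. Their total is at most $\sqrt{4R^K\alpha K\delta/\varepsilon}\leq\varepsilon$.
\end{proof}

Call a claim {\em heavy} if its frequency is at least $\eta$. The {\em top} of a list is the largest heavy claim in it, if there is one. For an interval $J$ of ranks, let $\mu[J]$ be the $\mu$-mass of the lists whose top lies in $J$.

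Apply Lemma \ref{lem:stable} with the parameter $\xi$ to the distribution $\psi$ proportional to $\fr$. This gives a set $\calR$ with $|\calR|\eta\leq\varepsilon$. For a rank $a$, let $\calW_a\subseteq(\calZ'\cup\{\bot\})^{3L}$ consist of the blocks in which each of the three lists contains an item, and the $\step$ of their three largest claims lies in $\calR$ and exceeds $a$.

\begin{property}[Sampling]\label{pro:samp}
There are numbers $\gamma(J)\geq0$ such that $\sum_J\gamma(J)^2\leq4\alpha^2$ for every family of disjoint intervals. Moreover, if $\mu[J]\geq\theta$ and $a=\min J$, then $\gamma(J)>0$ and
\[
w(\calW_a)\geq\frac{\mu[J]}{96\gamma(J)} .
\]
\end{property}
\begin{proof}
{\em Types determine tops.}
In a submarket $(x,h)$, write $h(r)$ for $h(\hat r(x))$. The type of a list is the sequence of hash values of its claims. Call $r$ {\em isolated} if the claims $r'\neq r$ with $h(r')=h(r)$ have total frequency less than $\eta'$. For generic $x$ and random $h$, Markov's inequality shows that a given list has a non-isolated claim with probability at most $L^2/(b\eta')=\varepsilon$.

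Let $\mu_{x,h}(\zz)=\min(\mu(\zz),I_1(x,\langle\zz\rangle_x))$ if $x$ is generic and all claims of $\zz$ are isolated, and let it be 0 otherwise. By Property \ref{pro:comp}, the average total mass of $\mu-\mu_{x,h}$ is at most $3\varepsilon$. Distinct lists in the support of $\mu_{x,h}$ correspond to distinct traders, with budgets at least $\mu_{x,h}(\zz)$. An isolated claim does not share its hash value with a different heavy claim. So two lists in this support that have the same type have the same heavy claims, and hence the same top.

Let $\bar u_\sigma$ be the largest utility of a trader of type $\sigma$. Let $f$ select these traders, and round $\bar\uu/\|\bar\uu\|_2$ down to an admissible vector $\vv$. The rounding error has norm at most $1/2$, so the good $(\vv,f)$ has load at least $\|\bar\uu\|_2/2$. Hence $\|\bar\uu\|_2\leq2\alpha$.

Let $\gamma_{x,h}(J)^2$ be the sum of $\bar u_\sigma^2$ over the types of those lists in the support of $\mu_{x,h}$ whose top is in $J$. Put $\gamma(J)^2=\Ex_{x,h}\gamma_{x,h}(J)^2$. Disjoint intervals have disjoint sets of types, which proves the first statement.

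\medskip\noindent{\em Goods that see the interval.}
Let $W=\mu[J]\geq\theta$ and $\gamma=\gamma(J)$. Call a submarket {\em typical} if its price is at most 8, if $\gamma_{x,h}(J)\leq3\gamma$, and if the lists with top in $J$ have $\mu_{x,h}$-mass at least $W/2$. The fraction of typical submarkets is at least $1-\frac18-\frac19-\frac{6\varepsilon}\theta\geq\frac12$.

Fix a typical submarket. Call a list {\em relevant} if it is in the support of $\mu_{x,h}$ and its top is in $J$. Let $\mu_\sigma$ be the $\mu_{x,h}$-mass of the relevant lists of type $\sigma$. For a good $g=(\vv,f)$, let $S_g$ be the set of types $\sigma$ for which $(\sigma,f(\sigma))$ is the trader of a relevant list. By (\ref{eqn:def}),
\[
\mu_\sigma\leq\sum_{g:\,\sigma\in S_g}p_g\bar u_\sigma v_\sigma .
\]
The types with $\bar u_\sigma^2>A\mu_\sigma$ have total mass at most $4\alpha^2/A=\theta/16$. The terms with $v_\sigma>A\bar u_\sigma$ sum to at most $8/A\leq\theta/16$, because $\|\vv\|_2\leq1$. Let $S'_g$ be $S_g$ without these two kinds of types, and let $\beta_g=\sum_{\sigma\in S_g'}v_\sigma^2$. Then
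\begin{equation}\label{eqn:dom}
v_\sigma^2\leq A^3\mu_\sigma\ \mbox{ for }\sigma\in S'_g,\qquad\mbox{and}\qquad\sum_gp_g\sum_{\sigma\in S'_g}\bar u_\sigma v_\sigma\geq\frac{3W}8 .
\end{equation}
The inner sum is at most $\gamma_{x,h}(J)\sqrt{\beta_g}$. So the goods with $\beta_g<\beta$ contribute at most $16\alpha\sqrt\beta=\theta/8$. It follows that $\gamma>0$ and that the goods with $\beta_g\geq\beta$ have total price at least $W/(12\gamma)$.

\medskip\noindent{\em Such a good sends a winning letter.}
Fix $g$ with $\beta_g\geq\beta$. Each $\sigma\in S_g'$ determines a relevant list. Call a sample {\em fine} if its type lies in $S'_g$, the hash value of the top of its list is flagged, and every claim in its list with a flagged hash value has frequency at least $\eta'$.

There are at most $L/\eta$ heavy claims, so the second condition excludes probability at most $\phi L/\eta=\beta/4$. For the third condition, let $r$ be any claim of a relevant list. Since $r$ is isolated, (\ref{eqn:dom}) gives
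\begin{equation}\label{eqn:bucket}
\sum_{\sigma\in S'_g:\ \sigma\ni h(r)}v_\sigma^2\leq A^3\bigl(\fr(r)+\eta'\bigr).
\end{equation}
At most $L/\phi$ values are flagged. So the third condition excludes probability at most $2A^3\eta'L/\phi=\beta/4$. Thus a sample is fine with probability at least $\beta/2$.

The non-blank entries of a fine sample are the values at $x$ of items of $\calZ'$. The largest claim among these items is at least the top, and hence at least $a$. By (\ref{eqn:bucket}), conditioned on the sample being fine, this largest claim equals $r$ with probability at most
\[
\frac{2A^3\fr(r)}{\beta/2}\leq B\psi(r).
\]
Hence the $\step$ of the largest claims of three independent fine samples lies outside $\calR$ with probability at most $6\xi B^3=1/2$. It always exceeds $a$. So each block of the letter sent by $g$ wins for $\calW_a$ with probability at least $\beta^3/16=1/L$. The $L$ blocks are independent, and the letter wins with probability at least $1/2$.

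At least half of the submarkets are typical, and half of each good is assigned to the letters it sends. Therefore $w(\calW_a)\geq\frac12\cdot\frac12\cdot\frac12\cdot\frac{W}{12\gamma}$.
\end{proof}

Together, the three properties force the heavy claims to advance further than the supply permits.

\begin{proof}[Proof of Lemma \ref{lem:main}]
Let $\tail(a)$ be the $\mu$-mass of the lists whose top is at least $a$. Because of the source letters, $\tail(0)\geq1/2$.

Let $J$ be an interval with $\mu[J]\geq\theta$ and $a=\min J$. The items of $\calZ'$ are valid. So if $\tau$ wins for $\calW_a$, then $\out(\tau)$ contains a claim that lies in $\calR$ and exceeds $a$. The claims in $\calR$ that are not heavy have total frequency at most $|\calR|\eta\leq\varepsilon$. By (\ref{eqn:mu}) and Properties \ref{pro:dec} and \ref{pro:samp},
\begin{equation}\label{eqn:progress}
\tail(a+1)\geq\frac{\lambda(\calW_a)}{16\alpha}-\varepsilon\geq\frac{\mu[J]}{1536\alpha^2\gamma(J)}-2\varepsilon\geq\frac{\mu[J]}{2000\alpha^2\gamma(J)} .
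\end{equation}
The last inequality uses $\gamma(J)\leq2\alpha$, $\mu[J]\geq\theta$ and $\varepsilon=\theta^2$.

We construct $0=a_0<a_1<\dots<a_T$ with $\tail(a_i)\geq\frac12(8000\alpha^3)^{-i}$. Given $a_i$ with $i<T$, note that $\tail(a_i)/2\geq\theta$. Let $a'$ be the least rank for which $J_i=[a_i,a']$ satisfies $\mu[J_i]\geq\tail(a_i)/2$. Then also $\tail(a')\geq\tail(a_i)/2$. Apply (\ref{eqn:progress}) to the interval of all ranks from $a'$ on, using $\gamma\leq2\alpha$. This gives
\[
\tail(a'+1)\geq\frac{\tail(a')}{4000\alpha^3}\geq\frac{\tail(a_i)}{8000\alpha^3},
\]
so we may take $a_{i+1}=a'+1$.

Next apply (\ref{eqn:progress}) to $J_i$ itself:
\[
\tail(a_i)\geq\tail(a_i+1)\geq\frac{\tail(a_i)}{4000\alpha^2\gamma(J_i)} .
\]
Thus $\gamma(J_i)\geq1/(4000\alpha^2)$ for each of the $T$ disjoint intervals $J_i$, and
\[
\sum_{i<T}\gamma(J_i)^2\geq\frac{10^8\alpha^6}{(4000\alpha^2)^2}>4\alpha^2 .
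\]
This contradicts Property \ref{pro:samp}. Hence {\tt LineFromPrices} returns a solution.
\end{proof}

\section{Remarks and Open Questions}

\subsection{Other Market Models}

Leontief utilities are piecewise linear, concave and homogeneous. Theorem \ref{thm:main} therefore rules out constant-factor algorithms for exchange economies in each of these classes, whether the factor is charged to the supply or to the utilities. With fixed budgets, the same utilities lead to a convex program \cite{Eis}. So the dependence of income on prices is, by itself, enough to turn a convex problem into one with no constant-factor approximation.

The uniqueness of the line enters the analysis only through (\ref{eqn:few}), which says that a frequent claim has few certificates. The order on ranks is used throughout. A general instance of a \PPAD\ problem offers neither.

\subsection{Open Questions}

Our reduction is quasi-polynomial and starts from a subclass of \PPAD. We do not know whether either restriction is necessary.

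\begin{question}[PPAD-Hardness for Every Constant?]
Is finding an $\alpha$-equilibrium of a Leontief economy \PPAD-hard, under polynomial-time reductions, for every constant $\alpha$?
\end{question}

In our economies each good has many owners. In the economies of \cite{CSVY,HT}, each trader is the sole owner of one good.

\begin{question}[One Good per Trader?]
Does Theorem \ref{thm:main} remain true when $\EE$ is the identity matrix?
\end{question}

\end{document}
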